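# Finite-time pinch-off in the three-dimensional Peskin problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Peskin problem describes a closed Hookean membrane immersed in a Stokes fluid. We prove that in three dimensions smooth embedded initial data can form a singularity in finite time. A twisted neck collapses to a point. Its radius vanishes linearly in time, the rescaled surface converges to a one-sheeted hyperboloid, and the membrane stays smooth elsewhere. The singularity is stable under axisymmetric perturbations. It occurs for data arbitrarily close to the round equilibrium in $W^{1,p}$ for every $p<\infty$, so the known global stability theorem in $W^{1,\infty}$ is sharp in this scale.

## 1. Introduction

The three-dimensional Peskin problem for an embedding $X(t):\mathbb S^2\to\mathbb R^3$ is
$$
\partial_tX(\xi)=\int_{\mathbb S^2}G(X(\xi)-X(\xi'))\,\Delta X(\xi')\,d\mu(\xi'),\qquad G(x)=\frac1{8\pi}\Big(\frac{\mathrm{Id}}{|x|}+\frac{x\otimes x}{|x|^3}\Big).\tag{1}
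$$
Equivalently, $U:=\partial_tX=u\circ X$, where $(u,p)$ decays at infinity, $\operatorname{div}u=0$, and
$$
\int_{\mathbb R^3}(\nabla u-p\,\mathrm{Id}):\nabla v\,dx=-\int_{\mathbb S^2}\nabla X:\nabla(v\circ X)\,d\mu\tag{2}
$$
for all compactly supported Lipschitz fields $v$. We write $\Gamma=X(\mathbb S^2)$.

### Previous results

In two dimensions, Lin–Tong [LT] and Mori–Rodenberg–Spirn [MRS] proved local well-posedness and stability of the equilibria. By [MRS], a solution can break down only if its $C^{1,\alpha}$ norm blows up or its arc-chord constant tends to zero. Tong–Wei [TW] proved global existence under a medium-size geometric condition.

In three dimensions, García-Juárez–Kuo–Mori–Strain [GKMS] proved local well-posedness, and Chen–Hu–Nguyen [CHN] extended it to critical spaces. García-Juárez–Haziot–Kuo–Mori–Zhou [GHKMZ] proved that data close to the identity in $W^{1,\infty}$ give global solutions converging to conformally parametrized round spheres. These results leave open whether every smooth embedding gives a global solution. To our knowledge, no singular solution was known in either dimension.

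Self-intersection is known for one-phase viscous free boundaries [CCFGG, CS, GG], where no fluid has to be expelled from the closing gap. A viscous fluid in the gap often prevents contact [Hi, GH], although a grazing collision of a rigid body can occur [HT]. For surface diffusion, a local geometric flow, pinch-off was recently constructed by Wheeler [Wh].

### Results

Let $(r,\vartheta,z)$ be cylindrical coordinates, $Q_\theta$ the rotation about the $z$-axis, and $v_h$ the horizontal part of a vector $v$. A map or vector field is *axisymmetric* if it commutes with every $Q_\theta$. Swirl is allowed. In conformal Mercator coordinates $(s,\theta)\in\mathbb R\times\mathbb S^1$ on the sphere, an axisymmetric map has a *profile* $\gamma:\mathbb R\to\mathbb R^3$, and
$$
X(s,\theta)=Q_\theta\gamma(s),\qquad \Delta X\,d\mu=Q_\theta(\gamma''-\gamma_h)\,ds\,d\theta .\tag{3}
$$

Call $\xi$ a *regular point* of a $C^1$ map $X$ if $dX(\xi)$ is injective and no other point has the same image. A *pinched sphere* is a smooth axisymmetric map $\bar X$ such that:

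* one parallel is collapsed to a point of the axis, and there the derivative of the profile is neither horizontal nor vertical;
* all other points are regular.

Its image consists of two lobes meeting at a double-cone point. After a vertical translation, a shift of $(s,\theta)$, and possibly a reversal of $s$, we may assume
$$
\bar\gamma(0)=0,\qquad \bar\gamma'(0)=(0,a,b),\qquad a,b>0 .
$$

**Theorem 1.** *Let $\bar X$ be a pinched sphere and let $\delta,c_0>0$. There is a nonempty set $\mathcal O$ of smooth axisymmetric embeddings, open among such embeddings in the $C^3$ topology, with the following properties. Every $X_0\in\mathcal O$ satisfies $\|X_0-\bar X\|_{C^{1,4/5}}<\delta$, and the solution of (1) with datum $X_0$ has maximal existence time $T<\delta$. As $t\uparrow T$:*

1. *$X(t)$ converges in $C^{1,1/10}(\mathbb S^2)$ to a map $X_T$ that collapses one parallel to a point $x_T$. All other points are regular for $X_T$, and near them the convergence is smooth. The quantities $\|\partial_tX\|_{L^\infty}$ and $\|\nabla u\|_{L^2}$ stay bounded.*
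2. *There are $c,m>0$ and $z_1\in\mathbb R$ such that the radius of the neck is $(c+o(1))(T-t)$ and*
$$
\frac{\Gamma(t)-x_T}{T-t}\longrightarrow\{r^2=c^2+m^2(z-z_1)^2\}\quad\text{locally in }C^1 .
$$
3. *$|c-c_0|+|m-a/b|<\delta$.*

Thus the arc-chord condition fails while a subcritical Hölder norm stays bounded. By part 3, neither the pinching speed nor the cone angle is universal.

**Corollary 2.** *There are smooth embeddings $X_0^n$, bounded in $W^{1,\infty}(\mathbb S^2)$ and converging to the identity in $W^{1,p}$ for every $p<\infty$, whose solutions pinch off at times $T_n\to0$.*

In particular, the smallness assumption in [GHKMZ] cannot be replaced by smallness in the energy space, or in any $W^{1,p}$ with $p<\infty$. We make no claim about non-axisymmetric perturbations or about the two-dimensional problem.

### The mechanism

The profile $(\varepsilon,as,bs)$ generates a hyperboloid made of straight material lines under tension. Suppose these lines move toward the axis at unit speed. At distance $\rho$ from the centre, the fluid stress has size $1/\rho$, while the area element has size $\rho\,ds\,d\theta$. The force per unit *reference* area therefore stays bounded as $\varepsilon\to0$, and it is too weak to stop the lines.

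The proof makes this quantitative through an energy estimate for the material derivative of $u$, in the spirit of Hoff [Ho]. The error term in that estimate diverges as the neck closes. We control it with weighted Stokes estimates that are uniform in $\varepsilon$. These come from lifting the stream function to $\mathbb R^5$ and using the weighted positivity of the bilaplacian, an idea due to Maz'ya [Ma].

### Results used

**(L) Local existence** [GKMS, Theorem 1.2]. Let $0<\alpha<1$, and let $h^{k,\alpha}$ be the closure of $C^\infty$ in $C^{k,\alpha}$. For every embedding $X_0\in h^{1,\alpha}$, equation (1) has a unique local solution in $C_th^{1,\alpha}\cap C^1_th^{\alpha}$ consisting of embeddings. By uniqueness, axisymmetry is preserved.

We also use three classical facts about the Stokes system (see [Ga, Chapters III–IV] and [La]).

**(S1)** On a bounded Lipschitz domain, $H^{1/2}$ boundary data with zero flux have a divergence-free $H^1$ extension. The bound depends only on the Lipschitz character and size of the domain.

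**(S2)** Let $\Sigma\subset B_1$ be a smooth graph of small slope through $0$, and let $\omega$ be one side of it. If $(u,p)$ solves the homogeneous Stokes system in $\omega$ and is smooth up to $\Sigma$, then
$$
\|(\nabla u,p)\|_{L^4(\omega\cap B_{1/2})}\le C\big(\|(\nabla u,p)\|_{L^2(\omega)}+\|u\|_{W^{3/4,4}(\Sigma)}\big).\tag{4}
$$
Here $C$ depends only on the $C^{1,1/10}$ norm of $\Sigma$. This is the half-space $L^4$ estimate after cutting off and flattening. Likewise, each $C^k$ norm of $(\nabla u,\nabla p)$ in $\omega\cap B_{1/2}$ is controlled by $\|\nabla u\|_{L^2(\omega)}$ and higher norms of $\Sigma$ and $u|_\Sigma$. The corresponding interior estimates hold too.

**(S3)** A Stokes single-layer potential with smooth density on a smooth surface has continuous velocity. Its velocity and pressure are smooth up to the surface from each side, and depend smoothly on parameters.

## 2. Regularity away from the neck

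**Lemma 3.** *Let $\xi_0$ be a regular point of a $C^1$ map $\hat X$, and let $0<\alpha<1$. There are a disc $D'\ni\xi_0$, a $C^1$ neighbourhood $\mathcal V$ of $\hat X$, and a constant $C$ such that every solution as in (L) that stays in $\mathcal V$ on $[t_0,t_1)$ satisfies*
$$
\|X(t)\|_{C^{1,\alpha}(D')}+\|\partial_tX(t)\|_{C^\alpha(D')}\le C(1+\|X(t_0)\|_{C^{1,\alpha}}).
$$
*If $X(t_0)$ is smooth, all derivatives of $X$ are bounded on $D'\times[t_0,t_1)$.*

*Proof.* **Step 1: planar estimates.** Suppose a kernel on $\mathbb R^2$ satisfies
$$
|\nabla_y^i\nabla_{y'}^jk(y,y')|\le N|y-y'|^{-1-i-j},\qquad i,j\in\{0,1\}.
$$
We claim that for compactly supported $Z$,
$$
\Big[\int k(\cdot,y')\Delta Z(y')\,dy'\Big]_\alpha\le CN[\nabla Z]_\alpha .\tag{5}
$$
We may cut $k$ off at very large $|y'|$. With $g=\nabla Z$, the integral then equals $-\int\nabla_{y'}k\cdot(g(y')-g(y))\,dy'$.

Compare its values at $y_1,y_2$, where $|y_1-y_2|=h$. The disc $E=B(y_1,2h)$ contributes $O(N[g]_\alpha h^\alpha)$ to each value. Outside $E$, the difference of the two kernels integrated against $g-g(y_1)$ obeys the same bound. The remaining term is
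$$
(g(y_1)-g(y_2))\cdot\int_{E^c}\nabla_{y'}k(y_2,y')\,dy',
$$
and this integral is $O(N)$ by the divergence theorem. This proves (5).

Let $B$ be an injective $3\times2$ matrix, and let $P:\mathbb R^2\to\mathbb R^3$ have $\|\nabla P-B\|_\infty$ small. Set
$$
A_PZ(y)=\int G(P(y)-P(y'))\Delta Z(y')\,dy'.
$$
Estimate (5) applies to $A_P$. It also applies to each derivative of $A_P$ with respect to $P$, with $N$ bounded by a constant times the product of the Lipschitz seminorms of the directions.

For a smooth cutoff $\chi$ and for $Z$ supported in a fixed disc,
$$
\|\chi A_PZ-A_P(\chi Z)\|_{C^\alpha}\le C\|Z\|_{C^1}.\tag{6}
$$
Indeed, after one integration by parts the commutator acts on $Z$ and $\nabla Z$ through kernels of size $|y-y'|^{-1}$ whose $y$-gradients have size $|y-y'|^{-2}$.

The symbol of $-A_B$ at frequency $\omega$ is a positive multiple of $|\omega|^2$ times the integral of $|\zeta|^{-2}(\mathrm{Id}-\zeta\otimes\zeta/|\zeta|^2)$ over the line $B^T\zeta=\omega$. It is smooth away from zero, homogeneous of degree one, symmetric and positive definite. Hence $e^{tA_B}$ has $L^\infty$ operator norm at most $Ce^{-ct2^j}$ at frequencies of size $2^j$. Duhamel's formula on each Littlewood–Paley block gives
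$$
\sup_t[\nabla Z]_\alpha\le C\big([\nabla Z(t_0)]_\alpha+\sup_t[\partial_tZ-A_PZ]_\alpha\big)\tag{7}
$$
for $P=B$. By (5) and absorption, (7) also holds for $P=P(t)$ with $\sup_t\|\nabla P-B\|_\infty$ small.

**Step 2: localization.** Use a conformal coordinate at $\xi_0$ and put $B=d\hat X(\xi_0)$. If a disc $D\ni\xi_0$ and $\mathcal V$ are small, then $X|_D$ extends to such a map $P$.

Let $D_1\Subset D$, and let $\chi_2\in C_c^\infty(D)$ equal $1$ near $\overline{D_1}$. On $D_1$,
$$
\partial_tX=A_P(\chi_2X)+f(t,X),\qquad f(t,x)=\int G(x-X)\Delta((1-\chi_2)X)\,d\mu .\tag{8}
$$
Since $\xi_0$ is regular, the force generating $f$ is supported at a positive distance from $X(D_1)$. One integration by parts bounds all $x$-derivatives of $f$ near $X(D_1)$. Multiply (8) by $\chi_1\in C_c^\infty(D_1)$ and apply (5)–(7) to $\chi_1X$. This proves the first assertion.

**Step 3: higher derivatives.** Suppose $X$ is bounded in $C^{n,\alpha}_{\rm loc}(D)$, and put
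$$
Z=|h|^{-\sigma}\big(\partial^{n-1}X(\cdot+h)-\partial^{n-1}X\big).
$$
Assume $Z$ is bounded in $C^1_{\rm loc}(D)$ uniformly in $h$. This holds for $\sigma=\alpha$.

Apply the same operation to (8), using translation invariance and the Leibniz rule. Every term in which a derivative or the difference falls on $P$ or on $f(t,X)$ is bounded in $C^\alpha_{\rm loc}(D_1)$, because variations of $P$ cost only Lipschitz norms. By (6) and (7), $Z$ is therefore bounded in $C^{1,\alpha}_{\rm loc}(D)$.

The difference-quotient lemma [CC, Lemma 5.6] now lets us replace $\sigma$ by any $\sigma'\le1$ with $\sigma'<\sigma+\alpha$. After finitely many steps $\sigma=1$, which bounds $X$ in $C^{n+1,\alpha}_{\rm loc}(D)$. Time derivatives are then bounded by (8). ∎

We use (L) with $\alpha=1/10$. Finite coverings in space and time show that a solution with smooth datum is smooth on its whole maximal interval $[0,T)$. If $T<\infty$, then $X(t)$ cannot converge in $C^{1,1/10}$ to an embedding. Otherwise (5) would give convergence of $\partial_tX$ in $C^{1/10}$, and (L) would extend the solution.

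## 3. Geometry of thin necks

Fix a pinched sphere $\bar X$. Choose $\bar s>0$ with $|\bar\gamma'-(0,a,b)|<\min(a,b)/100$ on $[-\bar s,\bar s]$. Then choose $s_0\ll\bar s$ and $\eta\ll s_0$, depending only on $\bar X$. Put
$$
I=[-3s_0,3s_0],\qquad \mathcal F=\{|s|\ge s_0\}\cup\{\text{poles}\}.
$$

Let $X$ be axisymmetric with $\|X-\bar X\|_{C^{1,1/10}}\le\eta$. On $[-\bar s,\bar s]$, the components $\gamma_2$ and $\gamma_3$ are increasing, and $\gamma_2$ has a unique zero $s_*=O(\eta)$. Define the *neck parameter*
$$
\varepsilon=\gamma_1(s_*).
$$
Since $|\gamma_2|\ge0.9a|s-s_*|$ and $|\gamma_1-\varepsilon|\le0.1a|s-s_*|$, we have
$$
|\gamma_h(s)|\simeq|\varepsilon|+|s-s_*|\qquad(|s|\le\bar s).\tag{9}
$$
Points of $\mathcal F$ remain regular under a small $C^1$ perturbation. Hence $X$ is an embedding if $\varepsilon\ne0$. If $\varepsilon=0$, every point off the parallel $s=s_*$ is regular.

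Let $\mathcal G$ be the set of smooth such $X$ with $\varepsilon>0$. **All constants below are independent of $\varepsilon$.**

For estimates at a fixed time, translate vertically so that $\gamma_3(s_*)=0$, and set
$$
\rho(x)=\varepsilon+|x|,\qquad d(x)=\operatorname{dist}(x,\Gamma)\le\rho(x).
$$
Let $r_0=40as_0$, $z_0=4bs_0$ and $\mathcal C=\{r<r_0,\ |z|<z_0\}$. Our choices give two properties.

**(G1)** In $2\mathcal C$, the surface is a graph $r=R(z)<r_0/4$, with $R\simeq\varepsilon+|z|$ and $|R'|\le C$. In $\mathcal C$ we have $d\simeq|r-R(z)|$. The polar angle $\psi(z)$ of the profile at height $z$ satisfies $|\psi'|\le C/R$. The image of the band $s\in I$ lies in $\mathcal C$ and contains the part $|z|\le z_0/2$ of the graph.

**(G2)** For $x\in\Gamma$, the surface $\rho(x)^{-1}(\Gamma-x)$ is a graph with bounded $C^{1,1/10}$ norm in a ball of fixed radius about $0$.

For (G2) in the neck, note that the rescaled profile is bounded in $C^{1,1/10}$ and stays away from the axis by (9).

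Finally, Lemma 3 shows that, for small $\eta$, a solution staying in $\mathcal G$ satisfies
$$
\|X(t)\|_{C^{1,4/5}(\mathcal F)}+\|U(t)\|_{C^{4/5}(\mathcal F)}\le C(1+\|X_0\|_{C^{1,4/5}}).\tag{10}
$$

## 4. Stokes estimates uniform in the neck radius

Throughout this section $X\in\mathcal G$.

### 4.1. The pressure

For smooth $Z:\mathbb S^2\to\mathbb R^3$, let $(u_Z,p_Z)$ solve (2) with $\nabla Z$ in place of $\nabla X$ on the right. Thus $(u,p)=(u_X,p_X)$.

**Lemma 4.** *For $0\le\beta<1$,*
$$
\int p_Z^2\rho^{-\beta}\le C\int|\nabla u_Z|^2\rho^{-\beta}+C\|\nabla Z\|_{L^2}^2 .
$$

*Proof.* We first show that, for $f$ smooth up to $\Gamma$ from each side,
$$
\int f^2\rho^{-\beta}\le C\int d^2|\nabla f|^2\rho^{-\beta}+C\int_{\{d\ge c\}}f^2 .\tag{11}
$$
If $w\ge0$ is nondecreasing and $g$ vanishes for large $t$, then $\int_0^\infty g^2w\le\int_0^\infty g^2(tw)'$. Integration by parts and Cauchy–Schwarz give
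$$
\int_0^\infty g^2w\,dt\le4\int_0^\infty t^2(g')^2w\,dt.\tag{12}
$$
Suppose first that $f$ is supported in $\mathcal C$. We treat three regions.

* In $r>R$ we have $\rho\simeq r$. Apply (12) with $t=r-R$ and $w=r^{1-\beta}$.
* In $r\le3R/4$ we have $d\simeq\rho\simeq\varepsilon+|z|$. Write $r=\tau R(z)$, so that $dx=R^2\tau\,d\tau\,d\vartheta\,dz$. For fixed $\tau,\vartheta$, apply (12) on each side of $z=0$, with $t=|z|$ and $w=(\varepsilon+t)^{2-\beta}$.
* In $3R/4<r<R$, apply (12) with $t=R-r$ and $w=1$ to $f$ times a cutoff in $r/R$ that vanishes for $r\le R/2$. The previous case controls the cutoff error.

This proves (11) without the last term for such $f$. For $f$ supported in a small ball centred on $\Gamma\setminus\frac12\mathcal C$, use (12) in graph coordinates.

Now take a partition of unity of fixed scale near $\Gamma$. It produces the error $C\int d^2f^2\rho^{-\beta}$ over a bounded set. For small $c$, the part of this error with $d<c$ is absorbed on the left. This proves (11).

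Off $\Gamma$, the field $u_Z$ is biharmonic and $\nabla p_Z=\Delta u_Z$. Interior estimates on the balls $B(x,d(x)/2)$ give
$$
\int d^2|\nabla p_Z|^2\rho^{-\beta}\le C\int|\nabla u_Z|^2\rho^{-\beta}.
$$
One integration by parts in the pressure potential gives $|p_Z|\le Cd^{-3}\|\nabla Z\|_{L^1}$. Apply (11) to $p_Z$. ∎

### 4.2. The weighted Dirichlet problem

Let $\mathcal H$ be the space of axisymmetric divergence-free fields in $\dot H^1(\mathbb R^3)\subset L^6$, with $\langle v,w\rangle=\int\nabla v:\nabla w$. Let $\mathcal E$ be the orthogonal projection onto the orthogonal complement of the fields vanishing on $\Gamma$. Then $\mathcal Ev=v$ on $\Gamma$, and $\mathcal Ev$ solves the Stokes system off $\Gamma$. By (2), $\mathcal Eu=u$.

Call $v\in\mathcal H$ *tame* if it is smooth near $0$ and near infinity, with $\nabla^kv=O(|x|^{-1-k})$ at infinity. Every $\mathcal Ev$ is tame, because $0\notin\Gamma$. Set
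$$
N_\beta(v)^2=\int|\nabla v|^2|x|^{-\beta}\,dx .
$$

Each $v\in\mathcal H$ can be written
$$
v=r^{-1}(\partial_r\Psi\,e_z-\partial_z\Psi\,e_r)+r\Omega\,e_\vartheta ,
$$
where $2\pi\Psi(r,z)$ is the flux through any surface spanning the circle $(r,z)$. For a function $f(r,z)$, let $f\odot v$ be the field with potentials $(f\Psi,f\Omega)$. Explicitly,
$$
f\odot v=fv+r^{-1}\Psi\,(\partial_rf\,e_z-\partial_zf\,e_r).\tag{13}
$$
If $v$ vanishes on $\Gamma$, then so does $\Psi$, since each circle in $\Gamma$ bounds a cap of $\Gamma$. In that case $f\odot v$ also vanishes on $\Gamma$.

**Lemma 5.** *For $|\beta|<1$ and tame $v$, we have $N_\beta(\mathcal Ev)\le C_\beta N_\beta(v)$. Moreover, $v\mapsto f\odot v$ is bounded on $\mathcal H$ for every rotation-invariant $f\in C_c^\infty(\mathbb R^3)$.*

*Proof.* Put $\phi=\Psi/r^2$. Regard $\phi$ and $\Omega$ as functions of $y\in\mathbb R^4\times\mathbb R$ that are radial in the first factor. The azimuthal vorticity is $-r\Delta_y\phi$, and direct computation gives
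$$
\pi\langle v,\tilde v\rangle=\int_{\mathbb R^5}\big(\Delta\phi\,\Delta\tilde\phi+\nabla\Omega\cdot\nabla\tilde\Omega\big)\,dy.
$$
Define
$$
\mathcal N_\beta(v)^2=\int_{\mathbb R^5}\Big(\sum_{j=0}^2|y|^{2j-4}|\nabla^j\phi|^2+\sum_{j=0}^1|y|^{2j-2}|\nabla^j\Omega|^2\Big)|y|^{-\beta}dy .
$$
We have $|\nabla v|\le C(r|\nabla^2\phi|+|\nabla\phi|+r|\nabla\Omega|+|\Omega|)$. Hardy's inequality in $\mathbb R^4$, applied to $|y|^{-\beta/2}\nabla\phi$ and $|y|^{-\beta/2}\Omega$, gives $N_\beta\le C\mathcal N_\beta$. The product rule gives $\mathcal N_{-\beta}(|x|^{-\beta}\odot v)\le C\mathcal N_\beta(v)$.

We claim that, whenever $\mathcal N_\beta(v)<\infty$,
$$
\langle v,|x|^{-\beta}\odot v\rangle\ge c_\beta\,\mathcal N_\beta(v)^2 .\tag{14}
$$
Write $\phi=|y|^{(\beta-1)/2}\phi_1$ and $\Omega=|y|^{(\beta-3)/2}\Omega_1$. Then $\mathcal N_\beta(v)$ is equivalent to $\|\phi_1\|_{H^2}+\|\Omega_1\|_{H^1}$ on the cylinder $\mathbb R\times\mathbb S^4$ with axial coordinate $\log|y|$.

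Take the Fourier transform in $\log|y|$, with dual variable $\tau$, and expand in spherical harmonics of degree $k\ge0$. With $\lambda=\beta/2+i\tau$, the two quadratic forms have symbols
$$
\big((k+\tfrac12)^2-\lambda^2\big)\big((k+\tfrac52)^2-\lambda^2\big)\qquad\text{and}\qquad(k+\tfrac32)^2-\lambda^2 .
$$
The real part of the first is $(A+\tau^2)(B+\tau^2)-\beta^2\tau^2$, where
$$
A=(k+\tfrac12)^2-\beta^2/4>0,\qquad B=(k+\tfrac52)^2-\beta^2/4\ge6.
$$
It is therefore at least $c_\beta(1+k^2+\tau^2)^2$. The real part of the second is at least $1+k^2+\tau^2$. This proves (14).

For $\beta=0$, density of test fields gives $\mathcal N_0\simeq N_0$ on $\mathcal H$. The second assertion follows.

For a tame field, $\phi$ and $\Omega$ are smooth near $0$. At infinity, $\nabla^j\phi=O(|y|^{-1-j})$ and $\nabla^j\Omega=O(|y|^{-2-j})$. Thus $\mathcal N_\beta$ is finite for $|\beta|<1$.

Let $h=v-\mathcal Ev$ and $\tilde h=|x|^{-\beta}\odot h$. Cutting off the potentials near $0$ and infinity approximates $\tilde h$, in $\mathcal N_{-\beta}$, by elements of $\mathcal H$ that vanish on $\Gamma$. Hence $\langle\mathcal Ev,\tilde h\rangle=0$, and
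$$
c_\beta\mathcal N_\beta(h)^2\le\langle h,\tilde h\rangle=\langle v,\tilde h\rangle\le N_\beta(v)N_{-\beta}(\tilde h)\le CN_\beta(v)\mathcal N_\beta(h).
$$
So $N_\beta(h)\le C_\beta N_\beta(v)$, which proves the lemma. ∎

From now on $\beta=9/10$. For an axisymmetric field $g$ on the image of the band $s\in I$, with cylindrical components $g^r,g^\vartheta,g^z$, put
$$
\|g\|_*=\|g\circ\gamma\|_{L^\infty(I)}+\|g\circ\gamma\|_{H^{1/2}(I)},\qquad \Psi_g(z)=\int_0^zR\,(g^zR'-g^r)\,dz' .
$$
Fix a smooth cutoff $\chi(z)$ supported in $|z|<z_0/2$ and equal to $1$ for $|z|\le z_0/4$.

**Lemma 6.** *There is a tame $v$, supported in $\mathcal C$, with $N_\beta(v)\le C\|g\|_*$ and*
$$
v=\chi g-\chi'R^{-1}\Psi_g\,e_r\quad\text{on }\Gamma\cap\mathcal C .
$$

*Proof.* Write $\chi=\sum_j\chi_j$, where $\chi_j$ is supported in an interval $J_j\subset(-z_0/2,z_0/2)$ of length $\ell_j$, with $R\simeq\ell_j$ on $J_j$ and $|\chi_j^{(k)}|\le C_k\ell_j^{-k}$. We can arrange that each dyadic size of $\ell_j$ occurs a bounded number of times. Set
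$$
g_j=\chi_jg-\chi_j'R^{-1}\Psi_g\,e_r.
$$
Its flux density is $R(g_j^zR'-g_j^r)=(\chi_j\Psi_g)'$, so its total flux is zero.

We have $|\Psi_g|+R|\Psi_g'|\le CR^2\|g\|_*$ and $|\psi'|\le C/R$. The one-dimensional $H^{1/2}$ seminorm is scale invariant. Hence, after dilation by $\ell_j^{-1}$, the field $g_j$ has $H^{1/2}$ norm at most $C\|g\|_*$.

After the same dilation, the domains
$$
\{z\in J_j,\ R/2<r<R\},\qquad\{z\in J_j,\ R<r<2R\}
$$
are uniformly Lipschitz. Apply (S1) in each, with data $g_j$ on $\Gamma$ and zero on the rest of the boundary. Extend by zero and average over rotations. We obtain $v_j\in\mathcal H$ with trace $g_j$, supported where $|x|\simeq\ell_j$, and satisfying $\|\nabla v_j\|_{L^2}^2\le C\ell_j\|g\|_*^2$. Since $\sum_j\ell_j^{(1-\beta)/2}\le C$, we may take $v=\sum_jv_j$. ∎

### 4.3. The main estimate at a fixed time

Define
$$
Y=\|\nabla U\|_{L^2(\mathbb S^2)}^2,\qquad\Theta=\|\nabla u\|_{L^4}^4+\|p\|_{L^4}^4,\qquad M=1+\|\nabla u\|_{L^2}+\|u\|_*+\|U\|_{C^{4/5}(\mathcal F)} .
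$$

**Proposition 7.** *For $X\in\mathcal G$,*
$$
\Theta\le C\big(Y^2+M^4\varepsilon^{-6/5}\big),\qquad \|\gamma\|_{C^{1,1/2}([-2s_0,2s_0])}\le C(1+\Theta^{1/4}).
$$

*Proof.* **Step 1: $N_\beta(u)\le CM$.** The flux through the neck needs separate treatment. Let $\Psi$ be the stream function of $u$ and put $q=\Psi(R(0),0)$. On the neck, $\Psi=q+\Psi_u$.

Let $f=\chi(z)\chi_0(r)$, where $\chi_0$ is a cutoff supported in $r<r_0$ and equal to $1$ for $r\le r_0/2$. Let $w$ be the swirl-free field with stream function
$$
f\cdot H\big(r/\sqrt{\varepsilon^2+z^2}\big).
$$
Here $H$ is smooth, vanishes near $0$, and equals $1$ on $[c,\infty)$, where $c$ is chosen so that $R\ge2c\sqrt{\varepsilon^2+z^2}$. Then $w$ is supported in $\{c'\varepsilon\le|x|\le C\}$ and $|\nabla w|\le C\rho^{-3}$. Consequently
$$
N_{\pm\beta}(w)^2\le C\varepsilon^{-3\mp\beta}.\tag{15}
$$
The trace of $w$ is $-\chi'R^{-1}e_r$ on $\Gamma\cap\mathcal C$ and zero elsewhere. It is supported away from the waist, so (2) gives
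$$
|\langle u,\mathcal Ew\rangle|=|\langle u,w\rangle|\le C.\tag{16}
$$

For $|z|<\varepsilon$, the field $\mathcal Ew$ has flux $2\pi$ through the horizontal disc $D_z$ of radius $R(z)$, and it vanishes on the boundary of that disc. Poincaré's inequality gives $1\le C\varepsilon^2\|\nabla\mathcal Ew\|_{L^2(D_z)}$. Squaring and integrating in $z$, we obtain
$$
N_0(\mathcal Ew)^2\ge c\varepsilon^{-3}.\tag{17}
$$

Take $v$ from Lemma 6 with $g=u$, and put $\tilde v=v+(1-f)\odot u$. The second summand vanishes in a fixed ball about $0$ and has energy at most $CN_0(u)^2$. Thus $\tilde v$ is tame and $N_\beta(\tilde v)\le CM$.

By (13), $u=\tilde v+qw$ on $\Gamma$. Hence $u=\mathcal E\tilde v+q\,\mathcal Ew$. Pair this identity with $\mathcal Ew$, and use Lemma 5 for both $\beta$ and $-\beta$ together with (15)–(17):
$$
c|q|\varepsilon^{-3}\le C+N_\beta(\mathcal E\tilde v)N_{-\beta}(\mathcal Ew)\le CM\varepsilon^{(\beta-3)/2}.
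$$
Therefore $|q|\le CM\varepsilon^{(3+\beta)/2}$, and so $|q|N_\beta(\mathcal Ew)\le CM$. This proves $N_\beta(u)\le CM$. Lemma 4 now gives
$$
\int(|\nabla u|^2+p^2)\rho^{-\beta}\le CM^2.\tag{18}
$$

**Step 2: the bound for $\Theta$.** By (G2), we can cover $\mathbb R^3$ by balls $B$ on which $\rho\simeq\ell$ and whose radii are comparable to $\ell$. We use boundedly many balls for each dyadic $\ell\gtrsim\varepsilon$. Each double $2B$ is either disjoint from $\Gamma$, or centred on $\Gamma$ and as in (S2) after rescaling.

Rescale $2B$ to unit size, leaving the values of $u$ unchanged and multiplying $p$ by the radius. By (18), the squared $L^2$ norm of the rescaled pair $(\nabla u,p)$ is at most $C\ell^{\beta-1}M^2$.

Suppose $2B\cap\Gamma$ lies in the image of the band $I$. The cylindrical components of the boundary data depend on one variable. After rescaling, their squared $H^1$ norm in that variable is at most $C(M^2+\ell Y)$. In one dimension $H^1\subset W^{3/4,4}$, so this controls the boundary term in (4).

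For the other boundary balls we have $\ell\simeq1$, and we may assume $2B\cap\Gamma\subset X(\mathcal F)$. There we use $C^{4/5}\subset W^{3/4,4}$.

Undoing the scaling in (4) gives
$$
\int_B(|\nabla u|^4+p^4)\le C\ell^{2\beta-3}M^4+C\big(\ell^{-1}M^4+\ell Y^2\big)\mathbf 1_{\ell\le C}.
$$
Summing over the balls proves the first estimate, since $2\beta-3=-6/5$.

**Step 3: regularity of the profile.** Let $[s-h,s+h]\subset I$, and let $e$ be a unit vector. Put $\Lambda(t)=(1-|t|)_+$ and $l(z)=\min(h,R(z)/2)$. Test (2) with
$$
v=\Lambda\Big(\frac{\gamma_3^{-1}(z)-s}{h}\Big)\,\Lambda\Big(\frac{r-R(z)}{l(z)}\Big)\,Q_{\vartheta-\psi(z)}e .
$$
Then $v(X(s',\theta))=\Lambda((s'-s)/h)Q_\theta e$ and $|\nabla v|\le C/l$. The support has height $O(h)$, so
$$
\int|\nabla v|^{4/3}\le C\int R\,l^{-1/3}dz\le Ch^{2/3}.
$$
By (2), (3) and Hölder's inequality,
$$
h^{-1}|\gamma(s+h)-2\gamma(s)+\gamma(s-h)|\le C\Theta^{1/4}h^{1/2}+Ch .
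$$
The characterization of $C^{1,1/2}$ by second differences finishes the proof. ∎

## 5. A criterion for pinch-off

Let $V=\partial_t\gamma$, so that $U=Q_\theta V$. On each side of $\Gamma$, put $\dot u=\partial_tu+u\cdot\nabla u$, and define $\dot p$ in the same way.

**Lemma 8.** *A smooth solution in $\mathcal G$ satisfies*
$$
\frac{dY}{dt}+\|\nabla\dot u\|_{L^2}^2\le C(Y+\Theta),\tag{19}
$$
$$
\|\partial_tV\|_{L^2(I)}\le C\|\nabla\dot u\|_{L^2},\qquad\Big|\frac d{dt}\|\nabla u\|_{L^2}\Big|\le\|\nabla\dot u\|_{L^2}+\Theta^{1/2}.\tag{20}
$$

*Proof.* By (S3), $\dot u$ is smooth up to $\Gamma$ from each side. Both traces satisfy $\dot u\circ X=\partial_tU$. Thus $\dot u$ is Lipschitz and belongs to $\dot H^1(\mathbb R^3)$.

Differentiate (2) in time, with $v$ transported by the volume-preserving flow of $u$. Then $v\circ X$ is constant in time, and the material derivative of $\nabla v$ is $-\nabla v\nabla u$. We get
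$$
\int(\nabla\dot u-\dot p\,\mathrm{Id}-J):\nabla v=-\int_{\mathbb S^2}\nabla U:\nabla(v\circ X),\qquad\operatorname{div}\dot u=\operatorname{tr}(\nabla u\nabla u),
$$
where $J=\nabla u\nabla u+(\nabla u-p\,\mathrm{Id})(\nabla u)^T$.

Subtract the equation for $(u_U,p_U)$. The surface force cancels, and the Fourier transform on $\mathbb R^3$ gives
$$
\|\nabla(\dot u-u_U)\|_{L^2}\le\|J\|_{L^2}+\|\operatorname{div}\dot u\|_{L^2}\le C\Theta^{1/2}.
$$
Lemma 4 with exponent $0$ then yields
$$
\|p_U\|_{L^2}\le C\big(\|\nabla\dot u\|_{L^2}+\Theta^{1/2}+Y^{1/2}\big).
$$
Now test the equation for $(u_U,p_U)$ with $\dot u$, which the decay at infinity permits:
$$
\frac12\frac{dY}{dt}=-\int\nabla u_U:\nabla\dot u+\int p_U\operatorname{div}\dot u
\le-\|\nabla\dot u\|_{L^2}^2+C\Theta^{1/2}\big(\|\nabla\dot u\|_{L^2}+\Theta^{1/2}+Y^{1/2}\big).
$$
Young's inequality gives (19).

For each $z\in\gamma_3(I)$,
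$$
|\dot u(R(z),z)|^2\le C\int_R^{2R}\big(|\nabla\dot u|^2+r^{-2}|\dot u|^2\big)\,r\,dr .
$$
In this region $r\simeq|x|$. Integration in $z$ and Hardy's inequality in $\mathbb R^3$ give the first bound in (20). The second follows from
$$
\tfrac12\tfrac d{dt}\|\nabla u\|_{L^2}^2=\int\nabla u:(\nabla\dot u-\nabla u\nabla u).\qquad∎
$$

Differentiating $\gamma_2(s_*(t),t)=0$ gives
$$
\dot s_*=-\frac{V_2}{\gamma_2'},\qquad\dot\varepsilon=V_1-\frac{\gamma_1'}{\gamma_2'}V_2\qquad\text{at }s=s_*(t).\tag{21}
$$
Both $U(0)$ and $\dot\varepsilon(0)$ are determined by $X_0$.

**Proposition 9.** *For every $K\ge1$ there is $\varepsilon_K>0$ with the following property. Suppose $X_0\in\mathcal G$ has neck parameter $\varepsilon_0<\varepsilon_K$ and*
$$
\|X_0-\bar X\|_{C^{1,1/10}}<\eta/2,\qquad\|X_0\|_{C^{1,4/5}}+\|U(0)\|_{H^1(\mathbb S^2)}<K,\qquad\dot\varepsilon(0)<-1/K.\tag{22}
$$
*Then $T\le2K\varepsilon_0$, and conclusions 1 and 2 of Theorem 1 hold. Moreover,*
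$$
\|X_T-X_0\|_{C^{1,1/10}}+|\dot\varepsilon(T-)-\dot\varepsilon(0)|\le C_K\varepsilon_0^{7/150}.\tag{23}
$$

*Proof.* Constants may now depend on $K$, but not on $\varepsilon_0$. Put $M_1=\|\nabla u\|_{L^2}+\|u\|_*$. Since $\|\nabla u\|_{L^2}^2=-\int\nabla X:\nabla U$, we have $M_1(0)\le C$.

Let $[0,T_1)\subset[0,T)$ be the maximal interval on which
$$
\|X-\bar X\|_{C^{1,1/10}}<\eta,\qquad\dot\varepsilon<-\frac1{2K},\qquad M_1<M_1(0)+1,\qquad Y<\varepsilon^{-1/4}.\tag{24}
$$
For small $\varepsilon_K$ we have $T_1>0$. On this interval $\varepsilon>0$, because $X(t)$ is an embedding. Hence $T_1\le2K\varepsilon_0$.

**Step 1: energy growth.** By (10) and (24), $M\le C$. Proposition 7 and (10) give
$$
\Theta\le C\varepsilon^{-6/5},\qquad\|X\|_{C^{1,1/2}(\mathbb S^2)}\le C\varepsilon^{-3/10}.\tag{25}
$$
Integrate (19), using $dt\le2K|d\varepsilon|$:
$$
Y(t)+\int_0^t\|\nabla\dot u\|_{L^2}^2\,dt'\le C\varepsilon(t)^{-1/5}.\tag{26}
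$$
For small $\varepsilon_K$, this improves the last condition in (24).

**Step 2: one halving of the neck.** Let $t<t'<T_1$, write $\varepsilon=\varepsilon(t)$, and suppose $\varepsilon(t')\ge\varepsilon/2$. Then $t'-t\le K\varepsilon$. By (20), (25), (26) and Cauchy–Schwarz,
$$
\|V(t')-V(t)\|_{L^2(I)}+\big|\,\|\nabla u(t')\|_{L^2}-\|\nabla u(t)\|_{L^2}\big|\le C\varepsilon^{2/5}.
$$
By (26), we also have $\|V(t')-V(t)\|_{H^1(I)}\le C\varepsilon^{-1/10}$. On an interval,
$$
\|f\|_{L^\infty}+\|f\|_{H^{1/2}}\le C\|f\|_{L^2}^{1/2}\|f\|_{H^1}^{1/2}.
$$
Therefore
$$
\|V(t')-V(t)\|_{L^\infty(I)\cap H^{1/2}(I)}\le C\varepsilon^{3/20}.
$$
Since $M\le C$, we have $\|X(t')-X(t)\|_{L^\infty}\le C\varepsilon$. Interpolating with (25) gives
$$
\|X(t')-X(t)\|_{C^{1,1/10}}\le C\varepsilon^{4/15}\big(\varepsilon^{-3/10}\big)^{11/15}=C\varepsilon^{7/150}.
$$

**Step 3: closing the bootstrap.** All these exponents are positive, so we can sum over successive halvings. For all $t<t'<T_1$,
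$$
\|X(t')-X(t)\|_{C^{1,1/10}}+\|V(t')-V(t)\|_{L^\infty(I)}+|M_1(t')-M_1(t)|\le C\varepsilon(t)^{7/150}.\tag{27}
$$
By (21), $|s_*(t)-s_*(0)|\le C\varepsilon_0$. The functions $V(\cdot,0)$ and $\gamma'(\cdot,0)$ are bounded in $C^{1/2}(I)$. Thus (21) and (27) imply
$$
|\dot\varepsilon(t)-\dot\varepsilon(0)|\le C\varepsilon_0^{7/150}.
$$
For small $\varepsilon_K$, every condition in (24) is strictly improved. Hence $T=T_1\le2K\varepsilon_0$.

**Step 4: the singularity.** The estimates in Step 2 also tend to zero with $t'-t$ as long as $\varepsilon$ is bounded below. Together with (27), this shows that $X(t)$ converges in $C^{1,1/10}$ to a map $X_T$, and that $V(t)$ converges uniformly on $I$.

If $\varepsilon(T-)>0$, then $X_T$ is an embedding, which contradicts the end of Section 2. So $\varepsilon(T-)=0$. Section 3 and Lemma 3 now give conclusion 1.

By (21), $s_*(t)$ converges to some $s_T$, and $\dot\varepsilon\to-\lambda$ for some $\lambda\ge1/(2K)$. The derivative of $\gamma_3(s_*(t),t)$ also converges, say to $-\lambda'$. Put $\tau=\gamma_T'(s_T)$. Then
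$$
\frac{\gamma(s_*(t)+(T-t)\sigma,t)-x_T}{T-t}\longrightarrow\lambda e_1+\lambda'e_3+\sigma\tau
$$
in $C^1_{\rm loc}$ as a function of $\sigma$. The limit is a line skew to the axis. Rotating it gives the hyperboloid in conclusion 2, with
$$
c=\lambda\tau_2/|\tau_h|,\qquad m=|\tau_h|/\tau_3.\tag{28}
$$
By (9), the minimum radius is attained at bounded $\sigma$, so it equals $(c+o(1))(T-t)$. Estimate (23) follows from Step 3. ∎

## 6. Construction of the initial data

It remains to satisfy (22) with $K$ independent of $\varepsilon_0$. We first prescribe the velocity on an exact hyperboloid and compute the force needed to produce it. We then bend the material lines slightly so that they exert this force.

**Proposition 10.** *Let $c_0,\delta>0$. For all small $\varepsilon>0$ there is $X_0\in\mathcal G$, with neck parameter $\varepsilon$, such that*
$$
\|X_0-\bar X\|_{C^{1,4/5}}<\delta,\qquad\|U(0)\|_{H^1}\le C,\qquad|\dot\varepsilon(0)+c_0|\le C\varepsilon^{9/10}.
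$$
*The constant $C$ is independent of $\varepsilon$.*

*Proof.* Put $\nu=(1-\beta)/2=1/20$. For a force profile $F$, write
$$
\mathcal S_X[F](x)=\iint G(x-X(s',\theta'))\,Q_{\theta'}F(s')\,ds'\,d\theta' .
$$

**Step 1: a model flow.** Choose smooth odd functions $f_2,f_3$ with $f_3'>0$ everywhere and $f_2>0$ on $(0,\infty)$. Require $(f_2,f_3)=(as,bs)$ near $0$ and $(f_2,f_3)=(\operatorname{sech}s,\tanh s)$ for large positive $s$. The profile $(0,f_2,f_3)$ defines a pinched sphere, to which Sections 3 and 4 apply.

Add $\varepsilon e_1$ times a fixed even cutoff equal to $1$ near $0$. This gives an embedding $X^m$ whose profile near $0$ is
$$
\gamma^m(s)=(\varepsilon,as,bs).
$$
Its image is invariant under $S=\operatorname{diag}(1,-1,-1)$. In a fixed small ball $B$ about $0$, it is an exact hyperboloid.

Apply Lemma 6 to the $S$-equivariant data $g(X^m(s,\theta))=-c_0Q_\theta e_1$. Average the resulting field under $S$, and then apply $\mathcal E$. By Lemma 5, we obtain an $S$-equivariant Stokes flow $u^0$ off the model surface with
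$$
N_\beta(u^0)\le C,\qquad u^0(X^m(s,\theta))=-c_0Q_\theta e_1\quad\text{for small }|s|.
$$
After rescaling by $\rho$, both the hyperboloid and these boundary data are bounded in every $C^k$. After shrinking $B$, (S2) gives, on each side of the surface,
$$
|\nabla^ku^0|\le C_k\rho^{-k-\nu},\qquad|\nabla^kp^0|\le C_k\rho^{-k-1-\nu}\qquad(k\ge1).
$$

The interior is connected, so $p^0\circ S-p^0$ is constant there. It vanishes at $0$, hence everywhere in the interior. We can therefore normalize the interior pressure to vanish at two fixed points $\pm z_2e_3\in B$ simultaneously. Normalize the exterior pressure to vanish at a fixed exterior point of $B$.

In the interior, integrate $\nabla p^0$ horizontally to the axis and then along the axis to the nearer of $\pm z_2e_3$. In the exterior, integrate radially outward to a fixed scale. This gives $|p^0|\le C\rho^{-1-\nu}$.

From now on write $\rho=\varepsilon+|s|$ on the surface. The area element is $O(\rho)\,ds\,d\theta$. The jump of the stress, per unit $ds\,d\theta$, is therefore a force $Q_\theta F(s)$ satisfying
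$$
|F^{(k)}(s)|\le C_k\rho^{-k-\nu}\qquad(k\ge0)\tag{29}
$$
on a fixed interval about $0$. Near the origin, $u^0$ solves the Stokes system with this surface force.

**Step 2: the datum.** Solve the linear ODE
$$
\zeta''-\zeta_h=F+\gamma^m_h,\qquad\zeta(0)=\zeta'(0)=0 .
$$
By (29),
$$
|\zeta''|\le C\rho^{-\nu},\qquad|\zeta'|\le C|s|^{1-\nu},\qquad|\zeta|\le C|s|^{2-\nu}.\tag{30}
$$
Let $\chi_1$ be a cutoff supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. Define
$$
\gamma_0=\bar\gamma+\chi_1(s/\kappa)\,(\gamma^m+\zeta-\bar\gamma).
$$
Since $\gamma^m-\bar\gamma=\varepsilon e_1+O(s^2)$, estimate (30) gives
$$
\|X_0-\bar X\|_{C^{1,4/5}}\le C\big(\kappa^{3/20}+\varepsilon\kappa^{-9/5}\big).
$$
Fix $\kappa$ small, and then take $\varepsilon$ small. Then $X_0\in\mathcal G$ is as close to $\bar X$ as required. It has $s_*=0$, neck parameter $\varepsilon$, and $\gamma_0'(0)=(0,a,b)$. By construction,
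$$
\gamma_0''-(\gamma_0)_h=F\qquad\text{for }|s|\le\kappa .
$$

**Step 3: the effect of moving the force.** Put $F_1=\chi_1(2s/\kappa)F$ and
$$
W=\mathcal S_{X_0}[F_1]\circ X_0-\mathcal S_{X^m}[F_1]\circ X^m .
$$
We claim that, for $|s|\le\kappa/4$,
$$
|\partial_sW|\le C\rho^{-2\nu},\qquad|W_h|\le C\rho^{1-2\nu}.\tag{31}
$$

For $\xi=(s,\theta)$ and $\xi'=(s',\theta')$ with $|s|,|s'|\le\kappa$, let $\rho'=\varepsilon+|s'|$ and $\bar\rho=\max(\rho,\rho')$. Measuring $|\theta-\theta'|$ on the circle, we have
$$
D:=|X^m(\xi)-X^m(\xi')|\simeq|s-s'|+\bar\rho\,|\theta-\theta'|.
$$
The displacement $\Xi=X_0-X^m=Q_\theta\zeta$ satisfies $|\Xi(\xi)-\Xi(\xi')|\le C\bar\rho^{1-\nu}D$. This is at most $D/2$ if $\kappa$ was chosen small. By the mean value theorem, the kernel
$$
k=G(X_0(\xi)-X_0(\xi'))-G(X^m(\xi)-X^m(\xi'))
$$
satisfies
$$
|k|\le C\bar\rho^{1-\nu}D^{-1},\qquad|\partial_sk|+\rho^{-1}|\partial_\theta k|\le C\bar\rho^{1-\nu}D^{-2}.
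$$
For $|s-s'|\le\rho/2$ we also have
$$
|\partial_sX^m(\xi)-\partial_sX^m(\xi')|\le CD/\rho,\qquad|\partial_s\Xi(\xi)-\partial_s\Xi(\xi')|\le C\rho^{-\nu}D.
$$
In that range it follows that $|(\partial_s+\partial_{s'})k|\le C\rho^{-\nu}D^{-1}$.

Fix $s$. Split $F_1$ with a cutoff in $s'$ that equals $1$ for $|s'-s|\le\rho/4$ and is supported in $|s'-s|\le\rho/2$. Keep this cutoff fixed when differentiating.

For the near part, $\iint D^{-1}ds'\,d\theta'\le C$. Its size is therefore at most $C\rho^{1-2\nu}$. Writing $\partial_s=(\partial_s+\partial_{s'})-\partial_{s'}$, integrating by parts and using (29), we bound its $s$-derivative by $C\rho^{-2\nu}$.

For the far part, $D\ge c\bar\rho$. Its derivatives $\partial_s$ and $\rho^{-1}\partial_\theta$ are bounded by
$$
C\int\bar\rho^{\,-1-\nu}(\rho')^{-\nu}\,ds'\le C\rho^{-2\nu}.
$$
The far part is axisymmetric, so its horizontal part has the same length as its $\theta$-derivative. This proves (31).

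**Step 4: the initial velocity.** We have
$$
U(0)=u^0\circ X^m+W+v_1\circ X_0-v_2\circ X^m,
$$
where
$$
v_1=\mathcal S_{X_0}[\gamma_0''-(\gamma_0)_h-F_1],\qquad v_2=u^0-\mathcal S_{X^m}[F_1].
$$
Both $v_1$ and $v_2$ solve the homogeneous Stokes system in a ball about $0$ whose radius depends only on $\kappa$. They are bounded in $L^2$ there, because the forces are bounded in $L^1$ and $u^0$ is bounded in $\dot H^1\subset L^6$. Their gradients are therefore bounded in a smaller ball. By axisymmetry, their horizontal parts are $O(r)$.

Thus, for $|s|\le c\kappa$,
$$
|\partial_sV(s,0)|\le C\rho^{-1/10},\qquad|V_h(s,0)+c_0e_1|\le C\rho^{9/10}.
$$
Away from $s=0$, the maps $X_0$ are uniformly smooth by (29), and uniformly embedded. Hence $U(0)$ is bounded in $C^1$ on the rest of the sphere.

Since $|s|^{-1/10}$ is square integrable, $\|U(0)\|_{H^1}\le C$. Finally, (21) gives $\dot\varepsilon(0)=V_1(0,0)=-c_0+O(\varepsilon^{9/10})$. ∎

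**Proof of Theorem 1.** Apply Proposition 10 with a tolerance much smaller than $\delta$ and $\eta$. The resulting data satisfy (22) with a single $K$ for all small $\varepsilon$. Choose $\varepsilon<\varepsilon_K$ small. Proposition 9 gives $T<\delta$ and conclusions 1 and 2. Conclusion 3 follows from (23) and (28).

By (5) and (8), the map $X_0\mapsto U(0)$ is continuous from $C^3$ embeddings to $C^1$. All the conditions just used are strict inequalities, so they persist in a $C^3$ neighbourhood of the chosen datum. Let $\mathcal O$ be the set of smooth axisymmetric maps in that neighbourhood. ∎

**Proof of Corollary 2.** We attach a small pinched bud to the round sphere. Choose smooth functions $f,g$ on $[0,\infty)$ such that:

* $f(t)=-t$ for $t\le1/4$, $f(t)=t$ for $t\ge3/4$, and the only positive zero of $f$ is a simple zero at $1/2$;
* $g=1$ on $[0,1/8]$, $g'<0$ on $(1/8,7/8)$, and $g=0$ on $[7/8,\infty)$.

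Define $P(y)=(f(|y|)\,y/|y|,\ g(|y|))$ for $y\in\mathbb R^2$. This map is smooth and equals $(y,0)$ for $|y|\ge1$. It collapses the circle $|y|=1/2$ to a double-cone point, and all its other points are regular.

Let $\varsigma:\mathbb R^2\to\mathbb S^2$ be inverse stereographic projection, and set $\Phi(y,z)=(1+z)\varsigma(y)$. The formula
$$
\bar X_n(\varsigma(y))=\Phi\big(n^{-1}P(ny)\big)
$$
defines pinched spheres. They are uniformly Lipschitz and equal the identity outside caps of radius $O(1/n)$. Hence they converge to the identity in $W^{1,p}$ for every $p<\infty$. Apply Theorem 1 to $\bar X_n$ with $\delta=1/n$. ∎

## References

[CC] L. Caffarelli, X. Cabré, *Fully Nonlinear Elliptic Equations*, AMS, 1995.

[CCFGG] A. Castro, D. Córdoba, C. Fefferman, F. Gancedo, J. Gómez-Serrano, Splash singularities for the free boundary Navier–Stokes equations, arXiv:1504.02775.

[CHN] K. Chen, R. Hu, Q.-H. Nguyen, Schauder-type estimates and well-posedness for nonlocal quasilinear evolution equations in fluid dynamics, arXiv:2604.10682.

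[CS] D. Coutand, S. Shkoller, On the splash singularity for the free-surface of a Navier–Stokes fluid, arXiv:1505.01929.

[Ga] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.

[GG] Y. Giga, Z. Gu, On existence of a collapsed bubble with surface tension in viscous incompressible fluid, arXiv:2606.31266.

[GH] C. Grandmont, M. Hillairet, Existence of global strong solutions to a beam–fluid interaction system, *Arch. Ration. Mech. Anal.* 220 (2016).

[GHKMZ] E. García-Juárez, S. V. Haziot, P.-C. Kuo, Y. Mori, H. Zhou, On the global asymptotic stability for the 3D Peskin problem at critical regularity, arXiv:2607.11731.

[GKMS] E. García-Juárez, P.-C. Kuo, Y. Mori, R. M. Strain, Well-posedness of the 3D Peskin problem, *Math. Models Methods Appl. Sci.* 35 (2025), 113–216; arXiv:2301.12153.

[Hi] M. Hillairet, Lack of collision between solid bodies in a 2D incompressible viscous flow, *Comm. Partial Differential Equations* 32 (2007).

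[Ho] D. Hoff, Global solutions of the Navier–Stokes equations for multidimensional compressible flow with discontinuous initial data, *J. Differential Equations* 120 (1995).

[HT] M. Hillairet, T. Takahashi, Blow up and grazing collision in viscous fluid solid interaction systems, *Ann. Inst. H. Poincaré C* 27 (2010).

[La] O. A. Ladyzhenskaya, *The Mathematical Theory of Viscous Incompressible Flow*, 2nd ed., Gordon and Breach, 1969.

[LT] F.-H. Lin, J. Tong, Solvability of the Stokes immersed boundary problem in two dimensions, *Comm. Pure Appl. Math.* 72 (2019), 159–226.

[Ma] V. G. Maz'ya, Behaviour of solutions to the Dirichlet problem for the biharmonic operator at a boundary point, *Equadiff IV*, Lecture Notes in Math. 703, Springer, 1979, 250–262.

[MRS] Y. Mori, A. Rodenberg, D. Spirn, Well-posedness and global behavior of the Peskin problem of an immersed elastic filament in Stokes flow, *Comm. Pure Appl. Math.* 72 (2019), 887–980.

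[TW] J. Tong, D. Wei, Geometric properties of the 2-D Peskin problem, *Ann. PDE* 10 (2024), Paper No. 24.

[Wh] G. Wheeler, Pinchoff by surface diffusion, arXiv:2608.21882.
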